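\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SPH}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cut}{\mathbin{\backslash\!\backslash}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\title{Short hierarchies\\ and elementary recognition of spatial graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that isomorphism of spatial graphs, with or without decorations, can be decided in time bounded by a tower of exponentials of fixed height. Such a tower also bounds the number of Reidemeister moves between two diagrams of the same spatial graph. This is new even for knots, where the best general bound was a tower whose height is exponential in the number of crossings.

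Both results follow from a bound on the number of simplices needed to make an isomorphism simplicial. To obtain it, we cut along a hierarchy with a fixed number of levels, and use hyperbolic geometry to control the isomorphism on the cutting surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Our main result}

A spatial graph is a finite graph, piecewise-linearly (``PL'') embedded in an oriented $3$-sphere. Two of them are isomorphic if some orientation-preserving PL homeomorphism of the spheres matches up their vertices and edges. Friedl, Munser, Quintanilha and Santos Rego \cite{FMQS} proved that this relation is decidable, also in the presence of decorations (vertex colorings, edge colorings, edge orientations). Their theorem comes with no estimate of the running time.

Write $\exp^k$ for the $k$-fold iterate of $x\mapsto 2^x$. We call a function \emph{elementary} if it is bounded above by $\exp^k$ for some fixed~$k$.

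\begin{thm}[Elementary detection of spatial graphs]\label{thm.main}
There are a constant~$k$ and an algorithm that decides whether two decorated spatial graphs are isomorphic in time at most $\exp^k(n)$, where $n$~is the length of the input.
\end{thm}

As in \cite{FMQS}, the input consists of triangulated $3$-spheres containing the graphs as subcomplexes. The algorithm is an exhaustive search, justified by the next result, which we prove in a sharper form as Theorem~\ref{thm.boundediso}.

\begin{thm}[Isomorphisms of elementary size]\label{thm.size}
There is a constant~$k$ with the following property. If two isomorphic spatial graphs are subcomplexes of triangulated $3$-spheres with at most $n$~simplices, then some isomorphism between them is simplicial on subdivisions with at most $\exp^k(n)$ simplices.
\end{thm}

Since this controls an actual homeomorphism, it has a consequence for diagrams.

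\begin{thm}[Elementary bound on Reidemeister moves]\label{thm.reidemeister}
There is a constant~$k$ with the following property. Any two diagrams of isomorphic decorated spatial graphs, each with at most $n$~crossings, vertices and edges, are related by at most $\exp^k(n)$ of Kauffman's Reidemeister moves for graphs \cite{Kau89}. Any two diagrams of the same link, each with at most $n$~crossings and components, are related by at most $\exp^k(n)$ classical Reidemeister moves.
\end{thm}

We have not computed~$k$, and these bounds are of no practical use.

\subsection{The bounds of Coward--Lackenby and Kuperberg}

The algorithm in \cite{FMQS} rests on the Haken--Matveev recognition theorem \cite{Mat07}, which compares hierarchies one surface at a time. In the quantitative version due to Mijatovi\'c \cite{Mij05}, each surface costs one exponential, and the number of surfaces grows with the input. Building on this, Coward and Lackenby \cite{CL14} bounded the number of Reidemeister moves between two diagrams of a link by $\exp^{c^n}(n)$, where $c$~is an explicit constant. This is still recorded as the best general bound in \cite{HL26}. Theorem~\ref{thm.reidemeister} replaces the height~$c^n$ by a constant. Lackenby \cite{Lac26} has recently obtained a polynomial bound for each fixed link type; the polynomial depends on the link.

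Kuperberg \cite{Kup19} showed that the homeomorphism problem for closed oriented $3$-manifolds can be solved in elementary time. In the hyperbolic case he appeals to Mostow rigidity, which yields a homeomorphism with no control on its complexity, and he leaves the existence of common subdivisions of elementary size as a conjecture. Theorem~\ref{thm.size} is the analogue of that conjecture for spatial graphs, and in particular for links.

\subsection{Extension results}

Most of our work goes into the following statement, restated as Theorem~\ref{thm.extension}.

\begin{thm}[Elementary extension from the boundary]
Let $X,X'$ be triangulated atoroidal $3$-manifolds, in the sense of Definition~\ref{dfn.core}. If a simplicial isomorphism $\partial X\to\partial X'$ extends to a homeomorphism, then it extends to one that is simplicial on subdivisions of elementary size.
\end{thm}

There are two ingredients. First, Haken manifolds have hierarchies with a fixed number of levels, provided that the surfaces may be disconnected and boundary-compressible. This is due to Jaco \cite[Chapter~IV]{Jac80}; see also the very short hierarchies of Aitchison and Rubinstein \cite{AR04}. We construct such a hierarchy of elementary size (Proposition~\ref{prop.twocuts}). The theory of Jaco and Oertel \cite{JO84} then bounds the image of each level under a homeomorphism, up to isotopy.

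Second, before passing to the next level we must bound the homeomorphism \emph{on} the cutting surface, where it could a priori be any mapping class (Proposition~\ref{prop.matching}). We join the two triangulations of the surface by a path of maps of bounded area into a hyperbolic manifold, and apply the pigeonhole principle. This is modeled on the covering theorem of Thurston and Canary \cite{Can96}, and the use of extremal length follows Minsky \cite{Min93}. The estimates for hyperbolic structures come from real algebraic geometry, as in the work of Kuperberg \cite{Kup19} and Scull \cite{Scu21}.

\subsection{The piecewise-linear setting}

We follow Rourke and Sanderson \cite{RS72}. Triangulations are finite simplicial complexes, subdivisions are linear, and homeomorphisms are PL. All $3$-manifolds are compact and oriented, and homeomorphisms between them preserve orientation. We write $X\cut R$ for the result of cutting~$X$ along a surface~$R$. Standard material on Haken manifolds, normal surfaces and hyperbolization \cite{Jac80,Mat07,Kap01} is used freely.

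\subsection{Structure of the paper}

Section~\ref{sec.basic} sets up the bookkeeping of complexity. Sections \ref{sec.hierarchies} and~\ref{sec.hyperbolic} provide the two ingredients, and Section~\ref{sec.extension} combines them. In Section~\ref{sec.graphs} we prove Theorem~\ref{thm.size}, first for the blocks of \cite{FMQS} and then in general. Theorems \ref{thm.main} and~\ref{thm.reidemeister} are deduced in Section~\ref{sec.algorithms}.

\section{Basic definitions}\label{sec.basic}

\begin{dfn}
The \textbf{size} of a triangulation is its number of simplices. The \textbf{complexity} of a subpolyhedron is the least size of a subdivision containing it as a subcomplex. The \textbf{complexity} of a homeomorphism is the least size of subdivisions on which it is simplicial.
\end{dfn}

Throughout, $n$~is an upper bound for the sizes of the given triangulations. A number, subpolyhedron or homeomorphism is \textbf{bounded} if it, or its complexity, is at most $E(n)$ for an elementary function~$E$. In each statement, the functions in the conclusion depend only on the functions in the hypotheses. We say that $h$~is \textbf{bounded on}~$Z$ if $Z$, $h(Z)$ and $h|_Z$ are bounded. The letters $E$ and~$C$, when used in estimates, denote elementary functions and absolute constants.

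The following two kinds of iteration preserve boundedness:
\begin{itemize}
\item a \emph{fixed} number of steps, each of elementary cost;
\item a \emph{bounded} number of steps, each replacing a complexity~$x$ by at most $E(n)x^C$.
\end{itemize}

In dimension at most~$3$, two subdivisions of sizes $a,b$ have a common subdivision of size at most $Cab$, obtained by intersecting their simplices. Complexity is therefore submultiplicative under composition, up to a constant, and a composition of boundedly many bounded homeomorphisms is bounded. Subdivisions of subcomplexes extend by coning, so compatible bounded maps can be glued. Derived neighborhoods of bounded subpolyhedra are bounded. A normal surface of weight~$w$ can be realized with complexity polynomial in $n$ and~$w$.

\begin{thm}[Balls and Seifert manifolds]\label{thm.mij}
Let $X$ be a $3$-ball or a Seifert fibered manifold with non-empty boundary. If a bounded homeomorphism $\partial X\to\partial X'$ extends to a homeomorphism $X\to X'$, then it extends to a bounded one.
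\end{thm}

This is due to Mijatovi\'c. He shows that two triangulations of~$X$ agreeing on~$\partial X$ are related by boundedly many Pachner moves and a homeomorphism fixing~$\partial X$; see \cite[Theorem~1.1]{Mij04}, and \cite{Mij03}, \cite[Section~5]{Mij04} for the ball. Each move is realized by a bounded homeomorphism. Applying the case of balls to dual cells, one sees that boundaries and bounded two-sided surfaces have collars with bounded product structures.

We also need the usual facts about surfaces, with bounds. A \textbf{filling pair} consists of two multicurves in minimal position whose complementary regions are discs and boundary collars.

\begin{lem}[Bounded surface topology]\label{lem.surfaces}
Let $h\colon\Sigma\to\Sigma'$ be a homeomorphism of connected oriented triangulated surfaces.
\begin{enumerate}
\item Some bounded homeomorphism has the same effect as~$h$ on the orientation and on the set of boundary circles.
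\item If $h$~carries a bounded graph, whose complementary regions are discs and boundary collars, onto a bounded graph, then $h$~is isotopic through such maps to a bounded homeomorphism.
\item If $A\subset\Sigma$ and $A'\subset\Sigma'$ are bounded filling pairs and the geometric intersection number $i(h(A),A')$ is bounded, then $h$~is isotopic to a bounded homeomorphism.
\item Two isotopic bounded essential multicurves, with labeled components, differ by a bounded homeomorphism isotopic to the identity.
\item If $\Sigma$~is closed or an annulus, any two isotopic bounded homeomorphisms $\Sigma\to\Sigma'$ are the two ends of a bounded homeomorphism $\Sigma\times I\to\Sigma'\times I$.
\end{enumerate}
\end{lem}

\begin{proof}
For~(1), cut each surface into a polygon and bring it to normal form. This takes boundedly many moves, each cutting a polygon with boundedly many sides along a diagonal. For~(2), straighten~$h$ on the edges and extend over the regions by coning, after cutting each collar along an arc. For~(3), put all curves in minimal position. Then $h(A)\cup A'$ is a graph with boundedly many edges. Its part in each complementary region of~$A'$ can be redrawn as a bounded graph, and (2)~applies.

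For~(4), push one multicurve across innermost bigons until it misses the other, and then across annuli. Every intermediate multicurve consists of boundedly many arcs parallel to arcs of the given ones. So there are boundedly many steps, with a common bound on their complexity.

For~(5), we may assume that one map is the identity, and call the other~$f$. Apply the procedure of~(4) to the two multicurves of a bounded filling pair and their $f$-images, the second time preserving the first multicurve. The resulting map preserves every cell of the filling pair, as in the Alexander method \cite[Section~2.3]{FM12}. Thus $f$~is a product of boundedly many bounded homeomorphisms supported in bounded discs, and each factor extends over $\Sigma\times I$ by coning. For a sphere use an edge in place of the filling pair. For an annulus use a spanning arc, after undoing its bounded winding by rotating a boundary circle.
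\end{proof}

By~(1), bounded filling pairs, generating loops and so on can be pulled back from a model surface. The only surfaces without filling pairs are spheres with at most three holes. For these, (1)~shows that every homeomorphism is isotopic to a bounded one.

\section{Short hierarchies}\label{sec.hierarchies}

In this section we construct the surfaces along which we will cut. Recall that fundamental normal surfaces and vertex normal surfaces have weight at most $2^{Cn}$ \cite[Lemma~6.1]{HLP99}.

\begin{lem}[Bounded discs]\label{lem.discs}
Let $X$ be an irreducible $3$-manifold.
\begin{enumerate}
\item Some bounded system of disjoint essential discs cuts~$X$ into boundary-irreducible pieces.
\item If the components of a bounded essential multicurve in~$\partial X$ bound discs in~$X$, then they bound a bounded system of disjoint discs.
\end{enumerate}
\end{lem}

\begin{proof}
Jaco and Tollefson \cite[Theorem~6.2]{JT95} find a system as in~(1) among the vertex surfaces.

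For~(2), consider one curve~$c$, and take as boundary pattern the $1$-skeleton of the complement of an annular neighborhood of~$c$. There is a reducing disc for this pattern, hence a fundamental one \cite[proof of Theorem~4.1.13]{Mat07}, and its boundary is parallel to~$c$. Now make the discs disjoint one at a time. Surgering a disc along innermost circles of its intersection with the previous ones adds at most one parallel copy of a subdisc per circle. Each disc therefore increases the total complexity polynomially.
\end{proof}

\subsection{Cores and tight surfaces}

\begin{dfn}\label{dfn.core}
A $3$-manifold~$X$ is \textbf{atoroidal} if it is connected and irreducible, $\partial X\neq\emptyset$, and every $\Z^2$ in $\pi_1X$ is conjugate into a boundary torus. It is a \textbf{core} if moreover it is boundary-irreducible, and neither a ball nor Seifert fibered. We write $\partial_+X$ for the union of the boundary components of genus at least~$2$.
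\end{dfn}

By a \textbf{hyperbolic manifold} we mean a connected $3$-manifold whose interior has a complete hyperbolic metric of finite volume.

For every $g\ge2$, one can glue $g$~truncated tetrahedra into a compact orientable manifold that has a hyperbolic metric with connected totally geodesic boundary of genus~$g$ \cite{FMP03}. Given a core~$X$, attach such a \textbf{cap} to each component of~$\partial_+X$ by a bounded homeomorphism, and call the result~$\widehat X$. Caps are irreducible, boundary-irreducible and acylindrical, and their groups contain no~$\Z^2$. Hence $\pi_1X$ injects into $\pi_1\widehat X$, and $\widehat X$~is hyperbolic by Thurston's theorem. A homeomorphism $X\to X'$ that is bounded on~$\partial_+X$ extends to $\widehat X\to\widehat X'$, if we use it to attach the same caps to~$X'$.

It follows that incompressible tori in~$X$ are boundary-parallel, and so are incompressible annuli whose boundary lies on the boundary tori. Moreover, $X$~contains no projective plane, no Klein bottle, and no M\"obius band with boundary on a boundary torus.

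\begin{dfn}
A \textbf{pattern} for a core~$X$ is a trivalent graph~$P$ cutting~$\partial_+X$ into discs. A subset of~$X$ is \textbf{clean} if it misses~$P$. For a properly embedded surface~$R$ transverse to~$P$, put
\[\kappa(R):=2\,|R\cap P|-\chi(R).\]
\begin{itemize}
\item $R$~is \textbf{$P$-boundary-incompressible} if the arc of every clean boundary-compressing disc cuts off a clean disc from~$R$.
\item $R$~is \textbf{tight} if it is orientable, incompressible and $P$-boundary-incompressible, no component is a disc, and $\kappa>0$ on every component.
\item A closed curve in~$R$ is \textbf{accidental} if it is not null-homotopic and can be homotoped into a boundary torus of~$X$, but not by a homotopy within~$R$.
\end{itemize}
\end{dfn}

The dual graph of the triangulation of~$\partial_+X$ is a bounded pattern. Note that a connected surface with $\kappa\le0$ is clean and has $\chi\ge0$.

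We import the following form of the Jaco--Oertel theorem \cite[Lemma~2.2 and Theorem~2.3]{Mij04}. A normal sum $R_1+R_2$ is \emph{reduced} if $R_1\cap R_2$ has the fewest components among decompositions of the same surface with isotopic summands. Its \emph{patches} are the pieces into which $R_1\cap R_2$ cuts $R_1$ and~$R_2$.

\begin{thm}[Summands of least weight surfaces]\label{thm.JO}
Let $R=R_1+R_2$ be a tight normal surface, of least weight under isotopies preserving~$P$. Then $R_1,R_2$ are incompressible and $P$-boundary-incompressible. If the sum is reduced, then all patches are $\pi_1$-injective, and no patch is a clean disc meeting only one component of $R_1\cap R_2$.
\end{thm}

The next proposition is a quantitative form of Matveev's finiteness theorem \cite[Section~6.3]{Mat07}, and we follow his argument.

\begin{prop}[Weight of tight surfaces]\label{prop.weight}
Let $X$ be a core with a pattern~$P$ in its $1$-skeleton. Every tight surface~$R$ is isotopic, preserving~$P$, to a normal surface of weight at most $2^{Cn}\kappa(R)$.
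\end{prop}

\begin{proof}
Take $R$ normal and of least weight, and write it as a sum of fundamental surfaces. Since $\kappa$~is additive, it suffices to show that $\kappa(G)\ge1$ for every summand~$G$. Suppose not, and let $R=R_1+G$ be reduced. Then $G$~is not a component of~$R$, so it meets~$R_1$. Theorem~\ref{thm.JO} and the properties of cores listed above exclude every possibility except that $G$~is a boundary-parallel torus.

Let $V$ be the product region cut off by~$G$. The patches of~$G$ are annuli, and so are the patches of~$R_1$ in~$V$. Suppose one of the latter has both ends on~$G$. An outermost such patch~$A$ is parallel to a patch $B\subset G$. Consider the regular exchanges along the two circles of~$\partial A$.
\begin{itemize}
\item If both join $A$ to~$B$, then $R$~has a torus component.
\item If neither does, then swapping $A$ and~$B$ shows that the sum was not reduced.
\item If exactly one does, then reversing both exchanges gives a surface isotopic to~$R$. It has the same weight and contains a fold, so its weight can be lowered.
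\end{itemize}
Hence all patches of~$R_1$ in~$V$ run from~$G$ to~$\partial X$. If a patch of~$G$ is joined to two of them, then $R$~has a clean annulus component. Otherwise each patch of~$G$ is joined to exactly one, and $R$~is isotopic to the lighter surface~$R_1$. Both are contradictions.
\end{proof}

Write $\kappa_+$ for the sum of $\max(\kappa,0)$ over the components of a surface.

\begin{lem}[Tight representatives]\label{lem.tight}
Let $X$ be a core with pattern~$P$, and let $R_0$ be an oriented surface whose dual class in $H^1(X)$ is non-zero on every boundary torus. Then $R_0$~is homologous to a tight surface~$R$ without accidental curves, with $\kappa(R)\le\kappa_+(R_0)$.
\end{lem}

\begin{proof}
Spheres, tori, discs and clean annuli vanish in $H_2(X,\partial X)$, so components with $\kappa\le0$ may always be discarded. Among the representatives with $\kappa>0$ on every component, consider those of minimal~$\kappa$. A component has at most $2+\kappa$ boundary circles, so we may choose one such~$R$ with the most boundary circles.

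By minimality, $R$~has no disc components. A compression lowers~$\kappa$ by~$2$, and creates no sphere and at most one clean disc. A non-trivial clean boundary-compression lowers~$\kappa$ by~$1$ and creates no clean disc. Both lower~$\kappa_+$, so $R$~is tight.

Suppose $R$~has an accidental curve. Push it off~$R$, and make its homotopy to a boundary torus transverse to~$R$. Boundary-compressing discs towards tori are clean, so by the loop theorem we can remove all arcs and inessential circles from the preimage of~$R$. Discard the part of the homotopy before the last accidental circle. The next circle, if any, can be homotoped to a torus along~$R$. We obtain a singular annulus in $X\cut R$ from an accidental curve to one of the annuli into which $\partial R$ cuts the tori.

By the enclosing theorem \cite{JS79}, this annulus deforms into a Seifert pair. That pair contains an embedded annulus from a boundary torus to a simple accidental curve~$\gamma$. Surgery along it cuts~$R$ along~$\gamma$ and brings the two new boundary circles to the torus. This preserves $\kappa$ and the homology class, and it creates no clean annulus because $\gamma$~is accidental. The number of boundary circles has increased, a contradiction.
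\end{proof}

\subsection{Decomposing cores into handlebodies}

We will add closed surfaces to a family one at a time. To avoid a tower of growing height, each addition must have polynomial cost. The reason it does is Kneser's observation that a normal surface cuts a simplex into pieces of which only a few are not products.

\begin{lem}[Small cohomology classes]\label{lem.classes}
Let $S$ be a closed two-sided normal surface of weight $w\ge0$ in a $3$-manifold~$X$. Let $Y$ be a component of $X\cut S$ with no boundary spheres. Then $Y$~contains an oriented properly embedded surface of complexity at most $E(n)(w+1)^C$ whose dual class is non-zero on every component of~$\partial Y$.
\end{lem}

\begin{proof}
The pieces of the simplices of~$X$ form a cell structure on~$Y$. Consider the matrix of $\partial\colon C_2(Y,\partial Y)\to C_1(Y,\partial Y)$. Normal arcs lie in~$\partial Y$, so only pieces of edges contribute. In each triangle of~$X$, one piece meets three pieces of edges, and all others meet two. Thus all columns have $\ell^1$-norm at most~$2$, except for at most~$n$ \emph{heavy} columns, of norm at most~$3$.

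The kernel is spanned over~$\Q$ by its vectors of minimal support. We show that each such vector has a bounded integral multiple. Discard the columns outside its support. Regard the non-heavy columns with two non-zero entries as the edges of a graph on the set of rows, and choose a spanning forest. Change the signs of rows so that each forest column has entries $1,-1$. Replace the rows of each tree by their sum, and delete the forest columns, which have become zero.

The new matrix again has a one-dimensional kernel of full support, and each non-heavy column has at most one non-zero entry. If such a column vanishes, or two of them share a row, there are no other columns. Otherwise each shares its row with a heavy column. So there are at most $4n+2$ columns, and Cramer's rule gives an integral kernel vector with entries at most $3^{4n+2}$. Each deleted coordinate is, up to sign, the total contribution of the remaining columns to the rows on one side of its forest edge. It is thus at most $3(4n+2)3^{4n+2}$.

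The image of $H^1(Y;\Q)$ in $H^1(\partial Y;\Q)$ is Lagrangian, so it projects non-trivially to each of the $b$~boundary components. For each component, pick one of our cycles whose dual class is non-zero there. A product of $b$~non-zero linear forms cannot vanish on all of $\{0,\dots,b\}^b$. Hence some combination of these cycles with coefficients in $\{0,\dots,b\}$ is non-zero on all components. The dual cocycle defines a PL map $Y\to S^1$, and we take the preimage of a regular value.
\end{proof}

\begin{prop}[Two cuts yield handlebodies]\label{prop.twocuts}
Let $X$ be a core without boundary tori. There is a bounded closed tight surface $S\subset X$, possibly empty, with the following property. Each component~$Y$ of $X\cut S$ is a core with a bounded pattern and a tight surface~$R_Y$, such that $\kappa(R_Y)$ is bounded and $Y\cut R_Y$ is a union of handlebodies.
\end{prop}

\begin{proof}
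Start with $S=\emptyset$. At each stage $S$~is a closed tight normal surface of some weight~$w$, whose components are parallel neither to each other nor to~$\partial X$. Since $\pi_1X$ contains no~$\Z^2$, each component~$Y$ of $X\cut S$ is a core without boundary tori. Triangulate its cells and take the dual graph on~$\partial Y$ as a pattern. Lemmas \ref{lem.classes} and~\ref{lem.tight} give a tight~$R_Y$ with $\kappa(R_Y)\le E(n)(w+1)^C$, whose dual class~$\alpha$ is non-zero on every component of~$\partial Y$.

Suppose some component of $Y\cut R_Y$ is not a handlebody. Compressing its boundary as far as possible gives a closed connected incompressible surface~$S_0$ in its interior, other than a sphere. It is $\pi_1$-injective in~$X$, and
\[0<-\chi(S_0)\le-\chi(\partial Y)-2\chi(R_Y).\]
Since $\alpha$~vanishes on~$S_0$, this surface is not parallel in~$Y$ to a component of~$\partial Y$. Closed incompressible surfaces in a product are parallel to its ends, so $S_0$~is not parallel in~$X$ to any component of $S\cup\partial X$ either. Replace~$S$ by a least weight representative of $S\cup S_0$. By Proposition~\ref{prop.weight}, applied to the original triangulation of~$X$ with a fixed pattern added, the new weight is at most $E(n)(w+1)^C$.

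By Kneser--Haken finiteness \cite[Chapter~III]{Jac80}, the process ends after boundedly many steps. The final weight is therefore bounded.
\end{proof}

\section{Surfaces in hyperbolic manifolds}\label{sec.hyperbolic}

In this section, $M$~is a triangulated hyperbolic manifold, and we identify $G:=\pi_1M$ with a lattice acting on~$\HH^3$.

\subsection{Short tuples}

\begin{dfn}
A tuple of boundedly many elements of~$G$ is \textbf{short} if some point of~$\HH^3$ is moved a bounded distance by all of its entries.
\end{dfn}

\begin{lem}[Bounded geometry]\label{lem.geometry}
The volume of~$M$ is bounded, and all loxodromic elements have translation length at least~$\epsilon$, with $1/\epsilon$ bounded. Every tuple of boundedly many based edge loops of bounded length is short.
\end{lem}

\begin{proof}
The volume is at most~$Cn$ by the Gromov--Thurston straightening argument, and the bound on~$\epsilon$ is \cite[Theorem~1.1]{Scu21}.

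Present~$G$ using the $2$-skeleton. Let $V$ be the real algebraic set of representations $G\to\mathrm{SL}_2(\mathbb C)$ for which two chosen generators of each boundary torus group have trace~$\pm2$. It is defined by boundedly many integer polynomials in boundedly many variables, with bounded degrees and coefficients. The conjugacy class of a lift of the holonomy is open in~$V$ by local rigidity \cite[Chapter~8]{Kap01}, and closed by irreducibility. By \cite{BR10}, a ball of bounded radius about the origin meets every component of~$V$. So after conjugation all generators have bounded matrix entries, and they move the base point of~$\HH^3$ a bounded distance.
\end{proof}

The lemma applies to every triangulation of~$M$ of bounded size. In particular, a homeomorphism $M\to M'$ takes tuples of bounded loops to short tuples, whatever its complexity.

\begin{lem}[Counting short tuples]\label{lem.counting}\leavevmode
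\begin{enumerate}
\item The short tuples that generate non-abelian subgroups fall into boundedly many conjugacy classes.
\item Let $c\in G$ commute with neither $a$ nor~$b$. If $(a,c,b)$ and $(a,c,c^kbc^{-k})$ are short, then $|k|$~is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose two non-commuting elements move~$y$ by at most a bounded distance~$L$. Then $y$~does not lie at depth greater than~$L$ in a Margulis horoball, as both elements would belong to its abelian stabilizer. Together with Lemma~\ref{lem.geometry}, this shows that every non-trivial element moves~$y$ by at least~$\eta$, with $1/\eta$ bounded.

By the volume bound, the points with this last property are covered by the $G$-translates of boundedly many unit balls, centered at such points~$y_j$. By a packing argument, boundedly many elements move a given~$y_j$ by at most $L+2$. This proves~(1).

A non-abelian subgroup has trivial centralizer, so a conjugator between two of our tuples is unique. Hence, for a fixed tuple, the set of points moved by at most~$L$ is covered by boundedly many unit balls. Being convex, it has bounded diameter.

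For~(2), let $x,y$ witness the shortness of the two tuples. Applying the last remark to $(a,c)$ bounds $d(x,y)$, and applying it to $(c,b)$ bounds $d(x,c^{-k}y)$. Thus $d(x,c^kx)$ is bounded. If $c$~is loxodromic, this distance is at least $|k|\epsilon$. If $c$~is parabolic, then $d(x,c^jx)$ increases with~$|j|$, and only boundedly many elements move~$x$ this little.
\end{proof}

\begin{cor}[No large twists]\label{cor.twist}
Let $h\colon M\to M'$ be a homeomorphism that is bounded on $Z\subset M$. Let $A\subset M$ be a $\pi_1$-injective annulus, attached to~$Z$ along its boundary circles, with $A$ and $h(A)$ bounded. Suppose that the components of~$Z$ meeting~$A$ have non-abelian image in~$G$. Then $h|_A$ is isotopic relative to~$\partial A$ to a bounded map.
\end{cor}

\begin{proof}
Extend $h|_Z$ to a bounded homeomorphism $f\colon Z\cup A\to h(Z\cup A)$. Up to isotopy, $h$~differs from~$f$ by the $k$-th power of a Dehn twist in~$A$. Let $c$ be a boundary circle of~$A$. Centralizers of non-trivial elements of~$G$ are abelian, so at the two ends of a bounded spanning arc there are bounded loops $a,b$ in~$Z$ that do not commute with~$c$. Base all three loops at one end of the arc, and let $a',c',b'$ be their images under~$f$. Their images under~$h$ are $a'$, $c'$ and $c'^kb'c'^{-k}$. Both triples are short, so $|k|$~is bounded.
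\end{proof}

\subsection{Controlling a homeomorphism on a surface}

Let $\Sigma\subset M$ be a connected oriented $\pi_1$-injective surface with $\chi(\Sigma)<0$, not necessarily properly embedded. We call it a \textbf{virtual fiber} if $\pi_1\Sigma$ has infinite index in its normalizer. By tameness and the covering theorem, the normalizer then has finite index in~$G$; if moreover $\Sigma$~is properly embedded, then $M\cut\Sigma$ consists of $I$-bundles (see \cite{Can96} and \cite[Chapter~4]{AFW15}).

\begin{prop}[Boundedness on a surface]\label{prop.matching}
Let $h\colon M\to M'$ be a homeomorphism such that $\Sigma$ and $h(\Sigma)$ are bounded. Assume that all essential non-peripheral simple closed curves in~$\Sigma$ are loxodromic.
\begin{enumerate}
\item If $\Sigma$~is not a virtual fiber, then $h\colon\Sigma\to h(\Sigma)$ is isotopic to a bounded homeomorphism.
\item If $\Sigma$~is a fiber of a fibration $M\to S^1$, the same holds after precomposing with a power of the monodromy.
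\end{enumerate}
\end{prop}

In the proof, a \emph{curve} is an essential non-peripheral simple closed curve, and $\ell(\gamma)$ is its translation length in~$\HH^3$. We use the Teichm\"uller space of~$\Sigma$, with boundary circles treated as punctures, and its Teichm\"uller metric~$d$. The extremal length $\Ext_\xi(\gamma)$ at a point~$\xi$ is the infimum of the reciprocal moduli of embedded annuli with core~$\gamma$. We import the following facts.
\begin{itemize}
\item We have $\Ext_\xi(\gamma)\le e^{2d(\xi,\xi')}\Ext_{\xi'}(\gamma)$ and $i(\gamma,\gamma')^2\le\Ext_\xi(\gamma)\Ext_\xi(\gamma')$; see \cite{Min93}.
\item If $\gamma$~has hyperbolic length~$l$ at~$\xi$, then $\Ext_\xi(\gamma)\le\frac12le^{l/2}$ \cite{Mas85}.
\item For small~$\delta$, the $\delta$-thick part of moduli space has diameter at most $C\log(|\chi(\Sigma)|/\delta)$ \cite{RT13}.
\item If finitely many isometries of~$\HH^3$ and their pairwise products have translation length at most~$L$, then some point is moved at most $L+C$ by each of these isometries \cite[Theorem~1.4]{BF21}.
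\end{itemize}

\begin{proof}
By Lemma~\ref{lem.surfaces}(1), we may assume that $\Sigma$~is not a pair of pants. Choose a bounded system of arcs~$\tau_0$ dividing~$\Sigma$ into triangles, with one vertex on each boundary circle and no other vertices, or with a single vertex if $\Sigma$~is closed. Choose such a system in $h(\Sigma)$ too, and let $\tau_1$ be its preimage.

A piecewise smooth Riemannian metric on~$\Sigma$ determines a point of Teichm\"uller space, as follows. To each boundary circle, of length~$b$ say, attach a flat cylinder of circumference and height~$b$, closed off by a flat disc punctured at its center. Let $\xi_j$ be the point obtained by making the triangles of~$\tau_j$ equilateral. A bounded curve in~$\Sigma$ crosses~$\tau_0$ boundedly often, and thickening it shows that its extremal length at~$\xi_0$ is bounded. The same holds at~$\xi_1$ for preimages of bounded curves in $h(\Sigma)$.

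\begin{claim}
For some bounded~$K$, the points $\xi_0$ and~$\xi_1$ are joined by a path in
\[\cK:=\{\xi : \ell(\gamma)^2\le K\Ext_\xi(\gamma)\text{ for all curves }\gamma\}.\]
\end{claim}

We first deduce the proposition. On~$\cK$ all extremal lengths are at least $\epsilon^2/K$, so $\cK$~lies in the $\delta$-thick part, with $1/\delta$ bounded. Hence there is a bounded~$D$ such that each $\xi\in\cK$ satisfies $d(\xi,\phi\xi_0)\le D$ for some mapping class~$\phi$. For such~$\phi$ and every curve~$\gamma$,
\[\ell(\phi\gamma)^2\le Ke^{2D}\Ext_{\xi_0}(\gamma).\]

Choose generators $a_1,\dots,a_r$ of $\pi_1\Sigma$ that are bounded simple loops, disjoint away from the base point. For $i\ne j$, one of $a_ia_j$ and $a_ia_j^{-1}$ is freely homotopic to a bounded simple loop. The $\phi$-images of all these simple loops have bounded translation length, by the inequality above or, for peripheral loops, by Lemma~\ref{lem.geometry}. The identity $\tr(ab)+\tr(ab^{-1})=\tr a\tr b$ extends this to all the products $a_ia_j$. Writing $\rho\colon\pi_1\Sigma\to G$ for the inclusion, we conclude that the tuple $(\rho\phi_*a_i)_i$ is short.

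By Lemma~\ref{lem.counting}, the homomorphisms $\rho\phi_*$ that arise fall into boundedly many conjugacy classes. Let $\cG$ be the group of mapping classes~$\psi$ for which $\rho\psi_*$ is conjugate to~$\rho$. If $\rho\phi_*$ and $\rho\phi'_*$ are conjugate, then $\phi'\in\cG\phi$. So $\cK$~is covered by the $\cG$-translates of boundedly many balls of radius~$D$. In the quotient by~$\cG$, our path is a connected set covered by boundedly many such balls. Therefore $d(\psi\xi_0,\xi_1)$ is bounded for some $\psi\in\cG$.

The elements of~$\cG$ are induced by the normalizer of $\pi_1\Sigma$. In case~(2), they are the powers of the monodromy. In case~(1), $\cG$~is finite, so its order is at most $42|\chi(\Sigma)|$ by Nielsen realization and the Hurwitz bound. Then $\cK$~itself is covered by boundedly many balls, and we may take $\psi=\mathrm{id}$.

Finally, let $A\subset\Sigma$ and $A'\subset h(\Sigma)$ be bounded filling pairs. The curves of $\psi(A)$ and $h^{-1}(A')$ have bounded extremal length at~$\xi_1$. Thus $i(h\psi(A),A')$ is bounded, and Lemma~\ref{lem.surfaces}(3) applies to~$h\psi$.

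\medskip\noindent\emph{Proof of the claim.}
Call a metric on~$\Sigma$ \emph{admissible} if its area and boundary length are bounded, and some $1$-Lipschitz map $\Sigma\to\HH^3/G$ induces~$\rho$. Let $K$ bound the area after the punctured discs have been attached. By the length--area inequality, an annulus of modulus~$m$ with core~$\gamma$ contains a simple representative of~$\gamma$ of length at most $\sqrt{K/m}$. This representative can be homotoped into~$\Sigma$ without increasing its length. Indeed, an arc that stays in an attached cylinder can be projected. A simple arc that crosses the cylinder has length at least~$2b$, and is homotopic to a boundary arc of length at most~$b$. Hence admissible metrics define points of~$\cK$. It remains to find a suitable path of them, continuous in the bi-Lipschitz sense.

Let $\tau$ be a division of~$\Sigma$ into $t$~triangles. Assign, equivariantly, a future timelike vector in Minkowski space to each lift of a vertex. Extend affinely over the triangles and project radially to the hyperboloid model of~$\HH^3$. Each triangle maps injectively onto a geodesic triangle, or else into a geodesic. So the pull-back~$q$ of the hyperbolic metric is a positive semi-definite form of area at most~$\pi t$, and it varies continuously with the vectors. Let $g_\tau$ be the equilateral metric. If $t$~and the boundary length of~$q$ are bounded, then $q+sg_\tau$ is admissible for all small $s>0$.

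For $\tau=\tau_j$, Lemma~\ref{lem.geometry} provides unit vectors for which all edges have bounded length. Then $q\le\lambda g_{\tau_j}$ for a bounded~$\lambda$. The linear path from $\lambda g_{\tau_j}$ to $q+sg_{\tau_j}$ is admissible, and it starts at~$\xi_j$.

After an isotopy, $\tau_0$ and~$\tau_1$ have the same vertices and are related by a finite sequence of flips \cite{Hat91}. We need no bound on its length. Keep the vectors chosen for~$\tau_0$, and consider a flip in a quadrilateral with vectors $v_1,\dots,v_4$. Inserting a central vertex with vector $(v_1+v_3)/2$ does not change the map. Move this vector linearly to $(v_2+v_4)/2$, and delete the vertex again. During this process there are $t+2$ triangles, and the map does not change on~$\partial\Sigma$. We interpolate linearly between the auxiliary metrics $sg_\tau$, with $s$~small enough for the whole sequence.

Having reached~$\tau_1$, move each vertex along a geodesic to the position chosen for~$\tau_1$. The boundary length stays bounded because displacement functions are convex. This completes the path.
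\end{proof}

\section{Extension from the boundary}\label{sec.extension}

We first treat one level of a hierarchy.

\begin{prop}[Boundedness on one level]\label{prop.level}
Let $h\colon X\to X'$ be a homeomorphism of cores that is bounded on~$\partial_+X$. Let $R$ be tight for a bounded pattern~$P$, with $\kappa(R)$ bounded and without accidental curves. If $\partial_+X=\emptyset$, assume that $R$~is a single fiber or that none of its components is a virtual fiber.

Then, after isotopies of $R$ and~$h$, the map~$h$ is bounded on the union of $\partial_+X$, $R$ and the boundary tori meeting~$R$. If $R$~is bounded, it need not be moved. If also $h(R)$ is bounded and $R$~is not a fiber, then $h(R)$ need not be moved either.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop.weight} to $R$ and $h(R)$, with patterns $P$ and $h(P)$, to make both surfaces bounded. The graph $P\cup\partial R$ cuts~$\partial_+X$ into discs. By Lemma~\ref{lem.surfaces}(2), we can make $h$~bounded on~$\partial_+X$ again without moving $h(R)$. Extend~$h$ to $\widehat X\to\widehat X'$. All further isotopies are relative to~$\partial_+X$.

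If $\partial_+X\ne\emptyset$, no component~$\Sigma$ of~$R$ is a virtual fiber in~$\widehat X$. Indeed, $\pi_1\Sigma$ fixes a vertex in the Bass--Serre tree of the splitting along~$\partial_+X$. If its normalizer had finite index, it would fix the whole tree. But caps are acylindrical, so two edges at a vertex belonging to a cap have trivial common stabilizer.

Thus Proposition~\ref{prop.matching} applies to each component~$\Sigma$ with $\chi(\Sigma)<0$. If $R$~is a fiber, the power of the monodromy is realized by an isotopy of~$X$. Remove from~$\Sigma$ collars of its boundary circles on~$\partial_+X$. We can then isotope~$h$ to be bounded on the rest of~$\Sigma$.

The other components of~$R$ are annuli, each with at least one end on~$\partial_+X$. If the other end lies on a torus, it is free to rotate, so $h$~can be made bounded on the annulus. If both ends lie on~$\partial_+X$, use Corollary~\ref{cor.twist}. The same corollary deals with the collars that we removed.

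Now $h$~is bounded on $\partial_+X\cup R$, and every component of this set has non-abelian image in $\pi_1\widehat X$. Apply Corollary~\ref{cor.twist} once more, to the annuli into which $\partial R$ cuts the tori. In each of these steps all components are treated simultaneously, so the number of steps is fixed.
\end{proof}

\begin{thm}[Elementary extension from the boundary]\label{thm.extension}
Let $X$ be atoroidal, or Seifert fibered with non-empty boundary. If a bounded homeomorphism $f\colon\partial X\to\partial X'$ extends to a homeomorphism $h\colon X\to X'$, then it extends to a bounded one.
\end{thm}

\begin{proof}
Suppose that for some properly embedded two-sided surface~$R$ we can isotope~$h$ to be bounded on $\partial X\cup R$. Then it suffices to prove the theorem for the components of $X\cut R$. Indeed, the resulting extensions glue to a bounded homeomorphism whose restriction to~$\partial X$ is isotopic to~$f$, and Lemma~\ref{lem.surfaces}(5) corrects it in a collar. We make this reduction six times, each time on all components at once. Balls and Seifert manifolds are set aside whenever they appear, by Theorem~\ref{thm.mij}.

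\begin{enumerate}
\item Take discs as in Lemma~\ref{lem.discs}(1). By Lemma~\ref{lem.discs}(2) and irreducibility, their images are isotopic relative to the boundary to bounded discs. The Alexander trick makes $h$~bounded on them. The pieces are atoroidal, so we are left with cores.

\item In each core with a boundary torus, Lemmas \ref{lem.classes} and~\ref{lem.tight} give a tight surface~$R$ with bounded~$\kappa$ and no accidental curves. Its dual class~$\alpha$ is non-zero on every boundary torus.

Suppose $\partial_+X=\emptyset$ and some component~$\Sigma$ is a virtual fiber. The other components lie in the $I$-bundles $X\cut\Sigma$, so they are parallel to~$\Sigma$. As $\alpha\ne0$, the surface~$\Sigma$ is non-separating, hence a fiber, and we replace $R$ by~$\Sigma$.

Now Proposition~\ref{prop.level} applies. Every $\Z^2$ in $\pi_1X$ is conjugate to a finite-index subgroup of a boundary torus group, so $\alpha$~is non-zero on it. The groups of the pieces of $X\cut R$ therefore contain no~$\Z^2$.

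\item Repeat the first step. We are left with cores without boundary tori.

\item Apply Proposition~\ref{prop.level} to the surface~$S$ of Proposition~\ref{prop.twocuts}.

\item Apply Proposition~\ref{prop.level} to the surfaces~$R_Y$. We are left with handlebodies.

\item Repeat the first step. Only balls remain.\qedhere
\end{enumerate}
\end{proof}

\section{Bounded isomorphisms of spatial graphs}\label{sec.graphs}

We recall some terminology from \cite{FMQS}. A spatial graph~$\Gamma$ in a $3$-sphere~$\SPH$ has support~$|\Gamma|$. Its \textbf{exterior}~$X$ is obtained by removing balls around the vertices and tubes around the edges. We take these from the second barycentric subdivision, so that $X$~is bounded. Circles called \textbf{junctures} divide~$\partial X$ into planar vertex regions and annular edge regions.

\begin{dfn}
Let $\Lambda$ be a sub-graph of~$\Gamma$, and let $U\subsetneq|\Lambda|$ be empty or a single vertex. A ball~$B$ \textbf{encloses} $(\Lambda,U)$ in~$\Gamma$ if $B\cap|\Gamma|=|\Lambda|$ and $\partial B\cap|\Gamma|=U$. If such a ball exists and $\Lambda\ne\Gamma$, we call $\Lambda$ a \textbf{summand} of~$\Gamma$. The complementary ball then encloses a summand too.
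\end{dfn}

The non-empty graphs without summands are the one-point graph and the \textbf{blocks} of \cite{FMQS}. Two isomorphisms are \textbf{alike} if they have the same effect on vertices and on oriented edges. If one of them respects given decorations, so does the other.

\subsection{The exterior of a block}

Let $\Gamma$ be a block other than a single edge with two endpoints. By \cite[Propositions 6.9 and 6.15, Lemma~6.16]{FMQS}, its exterior~$X$ is irreducible, all vertex and edge regions are incompressible, and all vertices have degree at least~$2$. Let $F$ be the union of the regions of the vertices of degree at least~$3$. The rest of~$\partial X$ consists of annuli and tori.

\begin{lem}[Bounded JSJ decomposition]\label{lem.jsj}
There is a bounded system $\cA\subset X$ of disjoint incompressible tori and annuli, with $\partial\cA$ in the interior of~$F$, that is canonical up to isotopy of $(X,F)$. Each component~$W$ of $X\cut\cA$, with $F_W:=F\cap W$, is of one of the following types:
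\begin{enumerate}
\item $\partial W$ consists of tori, and $W$~is Seifert fibered or hyperbolic;
\item $F_W\ne\emptyset$, and the double of~$W$ along~$F_W$ is hyperbolic;
\item $W$~is an $I$-bundle with horizontal boundary~$F_W$, over a surface with non-empty boundary and negative Euler characteristic.
\end{enumerate}
\end{lem}

\begin{proof}
The JSJ tori of an irreducible, boundary-irreducible manifold have bounded weight \cite[Section~2]{Mij05}. This settles the case $F=\emptyset$, in which $X$~is either such a manifold or a solid torus.

Otherwise, let $D$ be the double of~$X$ along~$F$, with its simplicial reflection~$\sigma$. It is irreducible, with incompressible toral boundary. We take for~$\cA$ the JSJ system of the pair $(X,F)$. It is the quotient of a $\sigma$-invariant JSJ system of~$D$, and is unique up to isotopy \cite{JS79,BS87}. The pieces of~$D$ are hyperbolic or Seifert fibered. In a Seifert piece the essential surface~$F_W$ is vertical or horizontal. This gives the three types.

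To bound the weight, we argue as Meeks and Scott \cite{MS86} do, using the PL area of Jaco and Rubinstein \cite{JR88}. A least area representative of a JSJ torus has least weight, and it is embedded or doubly covers an embedded Klein bottle. Any two such representatives are disjoint or have the same image. Choose one representative~$T$ for each $\sigma$-orbit of isotopy classes, and add~$\sigma T$.

If $\sigma$~preserves the class of~$T$, then $\sigma T=T$. Otherwise both surfaces would miss~$F$, and the product region between them would contain a component of~$F$, although every such component meets~$\partial D$. Replacing Klein bottles by the boundaries of thin invariant neighborhoods, we obtain an invariant JSJ system of bounded weight.
\end{proof}

On pieces of the third type a given homeomorphism may be arbitrarily complicated, so we have to replace it.

\begin{lem}[Replacing a map of $I$-bundles]\label{lem.ibundle}
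Let $h\colon(W,F_W)\to(W',F_{W'})$ be a homeomorphism of pieces of the third type. There is a homeomorphism~$g$ of these pairs that agrees with~$h$ on the vertical annuli, and whose restriction to~$\partial W$ is isotopic to a bounded map.
\end{lem}

\begin{proof}
Both pieces are handlebodies. Lemma~\ref{lem.discs}(1) gives free bases of their groups in which bounded loops are bounded words. The oriented core circles of the vertical annuli form two tuples of bounded cyclic words, related by~$h_*$.

By Whitehead's theorem \cite[Section~I.4]{LS77}, these tuples are related by a sequence of Whitehead automorphisms along which the total length never exceeds its maximum at the two ends. There are boundedly many tuples of that length. So the two tuples are related by an isomorphism~$\theta$ taking basis elements to bounded words. As $\theta$~respects the boundary classes, it is induced by a homeomorphism of the base surfaces \cite[Section~5.7]{ZVC80}. Lift this to a bundle map~$g$, composing with the flip of the fibers if necessary to preserve orientation. On each vertical annulus, $g$ and~$h$ have the same effect on the orientation and on the oriented core circle. We may therefore assume that they agree there.

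Let $\Sigma$ be a component of~$F_W$. The group $\pi_1g(\Sigma)$ has index at most~$2$ in $\pi_1W'$, and it has a basis of bounded loops. Nielsen reduction of this basis takes boundedly many steps. Hence bounded words of $\pi_1W'$ that lie in the subgroup are bounded words in this basis. So $g$~takes bounded curves of~$\Sigma$ to curves homotopic in $g(\Sigma)$ to bounded loops. By Lemma~\ref{lem.surfaces}, we can isotope~$g$ to be bounded on~$F_W$.

For the vertical annuli, embed $\pi_1W'$ in the group of a fixed hyperbolic manifold, sending the $i$-th basis element to $x^iyx^{-i}$, where $x,y$ generate a free group of rank two. Bounded words then form short tuples, and the proof of Corollary~\ref{cor.twist} applies.
\end{proof}

\begin{prop}[Bounded isomorphisms of blocks]\label{prop.blocks}
If $\Gamma$~has no summands, then for every isomorphism $\Phi\colon\Gamma\to\Gamma'$ there is a bounded isomorphism~$\Psi$ such that $\Phi$ and~$\Psi$ are alike.
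\end{prop}

\begin{proof}
By uniqueness of regular neighborhoods, we may assume that $\Phi$~restricts to a homeomorphism $h\colon X\to X'$ of exteriors respecting junctures. It suffices to find a bounded homeomorphism $X\to X'$ with the same effect on oriented junctures. Such a map extends over the meridian discs, the tubes and the vertex balls by coning, as in \cite[Proposition~6.3]{FMQS}. The extension is bounded because each tube is a chain of boundedly many stars.

If $\Gamma$~is a point or a single edge with two endpoints, then $X$~is a ball and Theorem~\ref{thm.mij} suffices. The empty graph reduces to the point. In all other cases, we may assume that $h$~carries~$\cA$ to the corresponding system~$\cA'$, respecting bounded collars. We regard the pieces~$W$ as the complementary components of these collars. On pieces of the third type, replace~$h$ as in Lemma~\ref{lem.ibundle}.

We check that $h|_{\partial W}$ is isotopic to a bounded map for the other two types as well. Let $T$ be a torus component of~$\partial W$. The kernels of the maps from $H_1(T)$ to the homology of the two sides of~$T$ in~$\SPH$ are generated by the two elements of a basis. By Cramer's rule, this basis has bounded coordinates with respect to a bounded pair of curves. Since $\Phi$~preserves it up to signs, $h|_T$ is isotopic to a bounded map.

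If $W$~is of the second type, then $F_W$ is totally geodesic in the double. So it is tight, has no accidental curves, and contains no virtual fiber. Proposition~\ref{prop.level}, applied to the double of~$h$ and to $R=F_W$, deals with the components of~$\partial W$ that meet~$F_W$.

The junctures and the circles coming from~$\partial\cA$ form a bounded essential multicurve in~$\partial W$. By Lemma~\ref{lem.surfaces}(4), we can choose the bounded map on~$\partial W$ to have the same effect as~$h$ on these oriented circles. Every piece is Seifert fibered or atoroidal, so Theorem~\ref{thm.extension} extends this map boundedly over~$W$.

For each component~$A$ of~$\cA$, we now have bounded maps at the two ends of its collar. Both are isotopic to~$h|_A$, since a homeomorphism of an annulus is determined up to isotopy by its effect on the oriented boundary circles. Lemma~\ref{lem.surfaces}(5) fills in the collars.
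\end{proof}

\subsection{Assembling isomorphisms of summands}

The following is a quantitative version of the uniqueness of enclosing balls \cite[Lemma~3.4 and Proposition~4.4]{FMQS}. A \emph{small tetrahedron} is a linear tetrahedron inside a simplex of~$\SPH$. It is bounded no matter how small it is.

\begin{lem}[Moving a ball]\label{lem.move}
Let $\Gamma$ be non-empty, and let $U$ be empty or a vertex. Let $B,B'$ be bounded balls that meet~$|\Gamma|$ exactly in~$U$ and contain~$U$ in their boundaries. Every bounded homeomorphism $f\colon B\to B'$ fixing~$U$ extends to a bounded homeomorphism of~$\SPH$ fixing~$|\Gamma|$ pointwise.
\end{lem}

\begin{proof}
If $U=\emptyset$, enlarge $B$ and~$B'$ by bounded fingers reaching a vertex, attached along discs that correspond under~$f$, and extend~$f$ by Theorem~\ref{thm.mij}. So let $U=\{v\}$. By passing through two small tetrahedra at~$v$, we may also assume $B\cap B'=\{v\}$.

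Take a bounded subdivision of~$\SPH$ on which $f$~is simplicial. Let $N$ be the star of~$v$ in its second barycentric subdivision. Then $B\cap N$ and $B'\cap N$ are cones over disjoint discs $D,D'\subset\partial N$, and $f$~is conical there. Let $B_0,B_0'$ be the closures of $B\setminus N$ and $B'\setminus N$. Join $D$ to~$D'$ by a bounded arc in $\partial N\setminus|\Gamma|$. Let $Q$ be a derived neighborhood of the union of $B_0$, $B_0'$ and this arc in the closure of $\SPH\setminus N$. It is a bounded ball that misses~$|\Gamma|$ and meets~$\partial N$ in a disc.

Define the extension to be the identity outside $Q\cup N$, and $f$ on~$B_0$. Extend it boundedly over the annulus $(Q\cap\partial N)\setminus D$. The closures of $Q\setminus B_0$ and $Q\setminus B_0'$ are balls, so Theorem~\ref{thm.mij} extends the map over~$Q$. Finally, cone over~$N$.
\end{proof}

\begin{lem}[Bounded enclosing balls]\label{lem.enclose}\leavevmode
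\begin{enumerate}
\item A minimal summand of~$\Gamma$ has no summands.
\item If $\Lambda$~has no summands and some ball encloses $(\Lambda,U)$ in~$\Gamma$, then some bounded ball does.
\end{enumerate}
\end{lem}

\begin{proof}
Both parts use one observation. Let $\Gamma_1,\Gamma_2$ be complementary summands of~$\Gamma$, and let $B_2$ enclose $(\Gamma_2,U')$. Suppose $B$~encloses $(\Lambda,U)$ in~$\Gamma_1$, and the interior of~$B$ misses~$U'$. Choose a small tetrahedron~$\delta$ that meets $B\cup|\Gamma_1|$ exactly in~$U'$. Lemma~\ref{lem.move} gives a homeomorphism~$g$ fixing~$|\Gamma_1|$ with $g(B_2)=\delta$. Then $g^{-1}(B)$ encloses $(\Lambda,U)$ in~$\Gamma$. If $B_2$~is bounded, so is~$g$, independently of~$B$.

For~(1), suppose the summand~$\Gamma_1$ has a pair of complementary summands. One of their two balls has interior disjoint from~$U'$, so the observation shows that $\Gamma_1$ is not minimal.

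For~(2), we show by induction that complexity $E(n)^m$ suffices, where $m\le n$ counts the vertices and edges of~$\Gamma$. All sub-graphs lie in the same triangulation, so $n$~does not change. If $\Lambda=\Gamma$, take the complement of a small tetrahedron.

Otherwise $\Gamma$~has a summand. By \cite[Propositions 6.9 and 6.11]{FMQS}, its exterior has a reducing sphere, or else it is irreducible and has a reducing disc disjoint from the junctures. This surface can be taken fundamental \cite[Section~4.1]{Mat07}. Coning off the disc as in \cite[Proposition~6.15]{FMQS}, we obtain in either case a bounded sphere dividing~$\Gamma$ into summands $\Gamma_1,\Gamma_2$. If it passes through a vertex~$v'$, then both summands have an edge at~$v'$.

As $\Lambda$~has no summands, it lies on one side, say in~$\Gamma_1$. By induction, a ball of complexity at most $E(n)^{m-1}$ encloses $(\Lambda,U)$ in~$\Gamma_1$. Its interior misses~$v'$, because all edges of~$\Gamma$ at a vertex in $|\Lambda|\setminus U$ belong to~$\Lambda$. The observation completes the step.
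\end{proof}

\begin{thm}[Isomorphisms of elementary size]\label{thm.boundediso}
For every isomorphism of spatial graphs $\Phi\colon\Gamma\to\Gamma'$, there is a bounded isomorphism~$\Psi$ such that $\Phi$ and~$\Psi$ are alike.
\end{thm}

\begin{proof}
We again use induction on~$m$, with Proposition~\ref{prop.blocks} as the base case. Let $\Gamma_1$ be a minimal summand, with complementary summand~$\Gamma_2$, and let $U=|\Gamma_1|\cap|\Gamma_2|$. By Lemma~\ref{lem.enclose}, there are bounded complementary balls~$B_i$ enclosing $(\Gamma_i,U)$. Likewise there are bounded complementary balls~$B_i'$ enclosing the $\Phi$-images. By Theorem~\ref{thm.mij}, some bounded homeomorphism~$f$ of the ambient spheres takes each $B_i$ to~$B_i'$ and $U$ to $\Phi(U)$.

Induction gives isomorphisms $\Psi_i\colon\Gamma_i\to\Phi(\Gamma_i)$, of complexity at most~$b$ say. Choose a small tetrahedron~$\delta$ on which $\Psi_1$~is linear, which meets~$|\Gamma_1|$ exactly in~$U$, and whose image is again a small tetrahedron. Choose a bounded homeomorphism $g\colon B_2\to\delta$ fixing~$U$, and put
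\[g':=\Psi_1\circ g\circ f^{-1}\colon B_2'\to\Psi_1(\delta).\]
Both $g$ and~$g'$ are bounded independently of~$b$. Extend them by Lemma~\ref{lem.move}, fixing $|\Gamma_1|$ and $\Phi(|\Gamma_1|)$ respectively. Then $g'^{-1}\Psi_1g$ agrees with~$\Psi_1$ on~$|\Gamma_1|$ and with~$f$ on~$B_2$.

Modify~$\Psi_2$ in the same way, so that it agrees with~$f$ on~$B_1$. Using the modified~$\Psi_i$ on~$B_i$ defines~$\Psi$, of complexity at most $E(n)b$. The induction has depth at most~$n$, so $\Psi$~is bounded.
\end{proof}

\section{Algorithmic theory of spatial graphs}\label{sec.algorithms}

The idea of turning a homeomorphism of controlled complexity into Reidemeister moves is due to Coward and Lackenby \cite{CL14}. For an elementary bound it is enough to control the size of the intermediate diagrams.

\begin{proof}[Proof of Theorem~\ref{thm.reidemeister}]
Regard a link as a graph with one vertex on each component. Draw the two diagrams with boundedly many straight segments, and lift them to polygonal graphs $\Gamma,\Gamma'$ in the interior of a tetrahedron $\Delta\subset\R^3$. View~$\Delta$ as a face of the boundary of a $4$-simplex. Both graphs are bounded, so Theorem~\ref{thm.boundediso} gives a bounded isomorphism~$\Psi$ respecting the decorations. By Lemma~\ref{lem.move}, we may assume that $\Psi$~is the identity outside~$\Delta$. We regard it as a homeomorphism of~$\R^3$, linear on the simplices of a bounded triangulation~$K$ of a much larger tetrahedron.

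A \emph{slide} of a polygonal graph moves one corner along a segment, through embeddings, while the other corners stay fixed. We also allow inserting or deleting a corner in the middle of a segment. An arc can be pushed across a linearly triangulated disc that otherwise misses the graph by a sequence of slides, one triangle at a time.

Translate~$\Gamma$ out of~$\Delta$ in a generic direction, moving its corners in turn by very short slides. Every intermediate graph has as many segments as~$\Gamma$, so its $\Psi$-image has boundedly many segments. These images start at~$\Gamma'$ and end at a translate of~$\Gamma$.

Consider one slide, of a corner from $p$ to~$q$, with neighboring corners~$u_i$. The triangles $pqu_i$ meet one another only along~$pq$, and they meet the rest of the graph only at the~$u_i$. After subdividing the slide, the open segment~$pq$ lies in one open simplex of~$K$. We can then choose~$w_i$ inside $pqu_i$ such that $\Psi$~is linear on $pqw_i$. The change in the image graph is achieved in three stages:
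\begin{itemize}
\item push across the discs $\Psi(pw_iu_i)$;
\item slide $\Psi(p)$ to $\Psi(q)$, with neighboring corners $\Psi(w_i)$;
\item push across the discs $\Psi(qw_iu_i)$.
\end{itemize}
Each of these discs has a linear triangulation of bounded size.

Thus $\Gamma'$ is joined to a translate of~$\Gamma$ by slides through graphs with at most $N$~segments, where $N$~is bounded. In general position, these slides project to Reidemeister moves \cite{Kau89} between diagrams with at most~$N^2$ crossings. For links we forget the vertices, and only the classical moves occur. Up to planar isotopy there are boundedly many such diagrams, even with labeled vertices and labeled oriented edges. A shortest sequence visits none of them twice, so its length is bounded.
\end{proof}

We finish with the recognition algorithm.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $\exp^{k_0}(n)$ be the bound from Theorem~\ref{thm.boundediso}. List all simplicial complexes~$K$ of at most this size. For each, list all ways of assigning to its simplices carrier simplices in both input triangulations. There are boundedly many candidates.

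For each candidate, we ask whether the vertices of~$K$ can be placed in their carriers so that $K$~subdivides both triangulations, and the resulting homeomorphism respects the orientations, the graphs and the decorations. This is a first-order sentence over the reals of bounded length. Cylindrical algebraic decomposition \cite{Col75} decides it in bounded time. By Theorem~\ref{thm.boundediso}, the decorated graphs are isomorphic exactly when some candidate passes the test.
\end{proof}

\end{document}
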